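\documentclass[10pt]{amsart}
\usepackage{a4wide,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Finite subdivision rules on the sphere at infinity]{Finite subdivision rules on the sphere at infinity of a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
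Let $G$ be a hyperbolic group whose boundary $\partial G$ is a $2$-sphere. Cannon and Swenson described $\partial G$ by a recursive sequence of coverings by overlapping sets of uncontrolled topology.

We prove that $\partial G$ carries a finite subdivision rule in the sense of Cannon, Floyd and Parry. Its tiles are closed disks, its vertices have valence three, and tiles of the same type are mapped to each other by elements of $G$. The edges are obtained from a H\"older continuous parametrization directed by an ordered graph, which is designed to make the parametrization injective. As a consequence, every cocompact Kleinian group has a Markov partition of the Riemann sphere into quasidisks.
\end{abstract}

\maketitle

\section{Introduction}

In 1994, J.~W.~Cannon gave a criterion for a sequence of finer and finer coverings of a surface to determine a quasiconformal structure~\cite{Cannon94}. His motivation was the conjecture that a hyperbolic group $G$ whose boundary $\partial G$ is a $2$-sphere acts properly and cocompactly by isometries on $\mathbb{H}^3$. Cannon and Swenson attached to every such group a sequence of coverings of $\partial G$, generated by a finite recursion, and showed that the action exists exactly when this sequence satisfies the criterion~\cite{CannonSwenson98}. The members of these coverings overlap and may be topologically wild. As a model for the recursion, Cannon, Floyd and Parry introduced \emph{finite subdivision rules}~\cite{CFP01}. Here the coverings are tilings by polygons of finitely many types, and each polygon is cut into smaller ones according to its type.

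Finite subdivision rules have since been studied in their own right, notably in complex dynamics. If a postcritically finite rational map has the whole sphere as its Julia set, then all its sufficiently high iterates come from finite subdivision rules. This was proved by Cannon, Floyd and Parry~\cite{CFP07}, and by Bonk and Meyer for all expanding Thurston maps~\cite{BonkMeyer17}. For groups, the one-dimensional prototype is the work of Bowen and Series, who built Markov partitions of the circle into intervals for cocompact Fuchsian groups~\cite{BowenSeries79}.

This paper deals with the question whether the model applies to the groups for which it was invented. \emph{Does the sphere $\partial G$ always carry a finite subdivision rule compatible with the action of $G$?} To our knowledge, the answer was not known even for the class of fundamental groups of closed hyperbolic $3$-manifolds.

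We show that the answer is yes for every hyperbolic group with $2$-sphere boundary. Torsion is allowed, and no action on $\mathbb{H}^3$ is used. Our method is the one by which Loridant decided which members of a class of cubic Rauzy fractals are disks~\cite{Loridant16}, following~\cite{AkiyamaLoridant11,Hata85}. The pieces of the boundary of a tile and their subpieces are arranged in an ordered graph. A numeration system sends the infinite walks of this graph to an interval, and this yields a parametrization of the boundary. It is continuous if consecutive walks lead to the same point, and the tile is a disk if no other walks do. In~\cite{Loridant16} the tile is given and the second condition may fail. We use the method in the opposite direction: we first build an ordered graph for which both conditions hold, and let it define the tiles.

The closest earlier results are the following. Coornaert and Papadopoulos gave symbolic presentations of the boundaries of hyperbolic groups~\cite{CoornaertPapadopoulos93}, and Pawlik proved that these boundaries are inverse limits of recursively defined finite complexes~\cite{Pawlik15}. Neither result gives a cell structure on the boundary. Rushton found explicit subdivision rules for several families of $3$-manifolds glued from polyhedra~\cite{Rushton12}. He later showed that the quasi-isometry type of every hyperbolic group is encoded by a finite subdivision rule acting on the $3$-sphere~\cite{Rushton17}. The cells of that rule lie in an auxiliary space, whereas ours tile $\partial G$ itself and are moved by $G$. Two ingredients of our proof have a history of their own. Redrawing a graph inside a finer one and passing to the limit is a device used for expanding maps in~\cite{FarrellJones79,CFP07,BonkMeyer17} and for plane tilings in~\cite{PriebeSolomyak01}. In our case there is no expanding map, and the redrawings at all places and scales have to be made consistent by other means. For this we use that nearby group elements can be told apart by their types, an idea found in~\cite{CoornaertPapadopoulos93} and, in the presence of torsion, in~\cite{Pawlik15}.

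Section~\ref{sec:main} contains the definitions and the statements. In Section~\ref{sec:graphs}, we draw a graph $\Gamma_n$ on $\partial G$ at every small scale and redraw it inside a finer graph $\Gamma_{n+k}$. Section~\ref{sec:param} turns these data into a parametrization and proves Theorem~\ref{ParamTheo}. The subdivision rule is assembled in Section~\ref{sec:proof}, and Section~\ref{sec:conc} lists some questions. A series of routine verifications is collected in Appendix~\ref{app:local}.

\section{Main results}\label{sec:main}

\subsection{The sphere at infinity}
Throughout, $G$ is a hyperbolic group with a fixed finite symmetric generating set, and its boundary $Z=\partial G$ is homeomorphic to the $2$-sphere. We refer to~\cite{GhysHarpe90,BridsonHaefliger99} for background. We write $|g|$ for the word length and $(x|y)$ for the Gromov product based at the identity. We fix a \emph{visual metric} $d$ on $Z$ with parameter $a>1$. This means that $d(x,y)$ and $a^{-(x|y)}$ agree up to a bounded factor.

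A \emph{disk} is a subset of $Z$ homeomorphic to the closed unit disk. A \emph{graph in $Z$} consists of finitely many points, the vertices, and finitely many arcs joining them, the edges, which meet only at common endpoints. Its \emph{open faces} are the components of its complement, and its \emph{faces} are their closures. Vertices, edges and faces are called \emph{cells}. A graph is \emph{cubic} if all its vertices have valence $3$. Besides the Sch\"onflies theorem, we use two facts of plane topology (see~\cite{Moise77,MoharThomassen01}).
\begin{itemize}
\item[(P1)] A finite graph in the plane is mapped onto a polygonal graph by some homeomorphism of the plane.
\item[(P2)] Every face of a $2$-connected graph in the sphere is a disk bounded by a cycle of the graph.
\end{itemize}
A simple closed curve has \emph{$B$-bounded turning} if any two of its points $x,y$ lie in a subarc of diameter at most $B\,d(x,y)$.

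\subsection{Finite subdivision rules}
Call a continuous map between CW complexes \emph{combinatorial} if it maps every open cell homeomorphically onto an open cell. Following~\cite{CFP01}, a \emph{finite subdivision rule} $\R$ consists of
\begin{itemize}
\item a finite $2$-dimensional CW complex $S$ that is the union of its closed $2$-cells, the characteristic map of each $2$-cell being a combinatorial map from a polygon with at least three vertices;
\item a subdivision $\R(S)$ of $S$;
\item a combinatorial map $\varphi:\R(S)\to S$.
\end{itemize}
An \emph{$\R$-complex} is a $2$-dimensional CW complex $X$ that is the union of its closed $2$-cells, together with a combinatorial map $\pi:X\to S$. The closed $2$-cells of $X$ are its \emph{tiles}, and the \emph{type} of a tile is the $2$-cell of $S$ onto which it is mapped. Pulling back $\R(S)$ by $\pi$ gives a subdivision $\R(X)$ of $X$. This is again an $\R$-complex, with the map $\varphi\circ\pi$, so the procedure can be iterated.

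Our main theorem reads as follows.

\begin{theorem}\label{MainTheo}
Let $G$ be a hyperbolic group whose boundary $Z$ is a $2$-sphere. There are a finite subdivision rule $\R$, an $\R$-complex $X_0$ with underlying space $Z$ and constants $\lambda>1$, $B\geq1$ such that the complexes $X_j=\R^j(X_0)$, with their maps $\pi_j:X_j\to S$, have the following properties.
\begin{itemize}
\item[(1)] Every tile of $X_j$ is a disk whose boundary has $B$-bounded turning. Every vertex of $X_j$ has valence $3$.
\item[(2)] If a tile $T$ of $X_j$ and a tile $T'$ of $X_{j'}$ have the same type, there is $\gamma\in G$ with $\gamma T=T'$ and $\pi_{j'}\circ\gamma=\pi_j$ on $T$. In particular, $\gamma$ carries all the subdivisions of $T$ to those of $T'$.
\item[(3)] The tiles of $X_j$ have diameter at most $B\lambda^{-j}$, and disjoint cells of $X_j$ are at distance at least $B^{-1}\lambda^{-j}$.
\end{itemize}
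\end{theorem}

The rule determines the large scale geometry of the group. Its \emph{history graph} has the tiles of all the $X_j$ as vertices. Two tiles of $X_j$ are joined if they meet, and every tile of $X_{j+1}$ is joined to the tile of $X_j$ containing it.

\begin{corollary}\label{HistCor}
The history graph is quasi-isometric to $G$.
\end{corollary}

We also obtain a two-dimensional counterpart of the partitions of Bowen and Series.

\begin{corollary}\label{MarkovCor}
There are disks $T_1,\ldots,T_N$ with disjoint interiors that cover $Z$, and elements $\gamma_1,\ldots,\gamma_N$ of $G$, such that every $\gamma_iT_i$ is a union of some of these disks. If $T_{i_{l+1}}\subset\gamma_{i_l}T_{i_l}$ for all $l\geq0$, then
$$\diam\big(\gamma_{i_0}^{-1}\cdots\gamma_{i_{l-1}}^{-1}T_{i_l}\big)\leq B\lambda^{-l}.$$
If $G$ is a cocompact Kleinian group, then the $T_i$ are quasidisks in the Riemann sphere.
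\end{corollary}

The boundaries of the tiles are provided by the next theorem. For a graph $\Gamma$, we denote by $|\Gamma|$ its abstract realization, in which every edge is a copy of $[0,1]$.

\begin{theorem}\label{ParamTheo}
There are integers $n_0$, $k\geq1$, $M\geq2$, a constant $B_0$ and, for each $n\geq n_0$, a finite simple $2$-connected cubic graph $\Gamma_n$ with an embedding $C_n:|\Gamma_n|\to Z$, such that the following holds.
\begin{itemize}
\item[(1)] The image under $C_n$ of a vertex is the image under $C_{n+k}$ of a vertex. The image under $C_n$ of an edge is the image under $C_{n+k}$ of a path with at least $2$ and at most $M$ edges.
\item[(2)] On every edge, $d(C_n(t),C_n(t'))\leq B_0\,a^{-n}|t-t'|^s$, where $s=k\log a/\log M$.
\item[(3)] If the image of a cycle has diameter at most $Aa^{-n}$, where $A\geq1$, then it has $AB_0$-bounded turning.
\end{itemize}
\end{theorem}

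Here is an outline of the construction. The graph $\Gamma_n$ is drawn in $Z$, with faces of size about $a^{-n}$ and with finitely many local pictures modulo $G$. Each of its edges is replaced by a nearby path in $\Gamma_{n+k}$. The iterated replacements are recorded by the walks of an ordered graph $\mathcal{G}^+$. An infinite walk determines both a number and a point,
$$[0,1]\xleftarrow{\ \phi\ }\{\textrm{walks of }\mathcal{G}^+\textrm{ starting from an edge }e\}\xrightarrow{\ \psi\ }Z,$$
and $C_n=\psi\circ\phi^{-1}$ on $e$. The tiles of $X_j$ are the faces of $C_n(|\Gamma_n|)$ for $n=n_0+jk$.

\section{Graphs for the boundaries of the tiles}\label{sec:graphs}

We first code the points of $Z$ by infinite words and make precise what it means for a construction to have finitely many local pictures. We then construct the graphs $\Gamma_n$ (Proposition~\ref{prop:Gamma}) and the replacement of their edges (Proposition~\ref{prop:theta}).

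\subsection{The language of the boundary}
Order the generators of $G$. The \emph{normal form} of an element is the lexicographically least geodesic word representing it. Prefixes of normal forms are normal forms, and the normal forms make up a regular language~\cite[Sections 2.5 and 3.4]{Epstein92}. A \emph{normal ray} is an infinite word all of whose prefixes are normal forms. It describes a geodesic ray from the identity. Every $x\in Z$ is the endpoint of a normal ray: take an accumulation point of the normal forms of a sequence tending to $x$.

Let $V_n$ be the set of elements of length $n$ that lie on a normal ray. We order $V_n$ lexicographically by normal forms. For $g\in V_n$, we define
\begin{itemize}
\item the \emph{state} $q(g)$, the set of infinite words that extend the normal form of $g$ to a normal ray;
\item the \emph{descendants} $gw\in V_{n+m}$, where $w$ is the prefix of length $m$ of a word in $q(g)$ (we then call $g$ an \emph{ancestor} of $gw$);
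\item the \emph{shadow} $\Sh(g)\subset Z$, the set of endpoints of the normal rays through $g$.
\end{itemize}
By regularity, there are finitely many states. The shadows of the elements of $V_n$ are compact and cover $Z$. The set $g^{-1}\Sh(g)$ depends only on $q(g)$, and $\Sh(g)$ is the union of the shadows of the descendants of $g$ in $V_{n+m}$. Finally, we put
$$N_R(g)=\{g'\in V_n\,;\,|g^{-1}g'|\leq R\},\qquad\St_R(g)=\bigcup_{g'\in N_R(g)}\Sh(g').$$

Approximation of two geodesic rays by a tree~\cite[Chapters 2 and 7]{GhysHarpe90} gives an integer $\kappa\geq1$ with the following property. For $g,g'\in V_n$, $x\in\Sh(g)$ and $y\in\Sh(g')$, the equalities
\begin{equation}\label{eq:tree}
|g^{-1}g'|=2\max\{0,n-(x|y)\},\qquad (g^{-1}x\,|\,g^{-1}y)=\max\{0,(x|y)-n\}
\end{equation}
hold up to an additive error of at most $\kappa$.

\begin{lemma}\label{lem:geom}
There are constants $L,\Lambda\geq1$ and $r_*>0$ such that the following holds. In (a)--(c), $g,g'\in V_n$ and no constant depends on $n,g,g'$.
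\begin{itemize}
\item[(a)] For $x\in\Sh(g)$ and $y\in Z$,
$$L^{-1}\min\{1,a^nd(x,y)\}\leq d(g^{-1}x,g^{-1}y)\leq L\min\{1,a^nd(x,y)\}.$$
\item[(b)] For every $R$ there is $A$ with $\diam\St_R(g)\leq Aa^{-n}$. For every $A$ there is $R$ such that $\dist(\Sh(g),\Sh(g'))\leq Aa^{-n}$ implies $g'\in N_R(g)$. In particular, $\St_R(g)$ then contains the closed $Aa^{-n}$-neighborhood of $\Sh(g)$.
\item[(c)] If $\kappa\leq m\leq n$, the ancestors $p,p'\in V_{n-m}$ of $g,g'$ satisfy $|p^{-1}p'|\leq\max\{\kappa,|g^{-1}g'|\}$.
\item[(d)] If $0<r\leq r_*$, every subset of $Z$ of diameter at most $r$ lies in the interior of a disk of diameter at most $\Lambda r$.
\end{itemize}
\end{lemma}

\begin{proof}
The second formula of~(\ref{eq:tree}) gives (a), and the first one gives (b). For (c), take $x\in\Sh(g)$ and $y\in\Sh(g')$. If $n-m\leq(x|y)$, then $|p^{-1}p'|\leq\kappa$. Otherwise,
$$|p^{-1}p'|\leq2(n-(x|y))-2m+\kappa\leq|g^{-1}g'|+2\kappa-2m.$$

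For (d), cover $Z$ by the interiors of disks of diameter less than $1/(2L)$. Let $\eta\in(0,1)$ be such that every closed ball of radius $\eta$ lies in one of these interiors. Put $r_*=\eta/L$ and $\Lambda=aL/\eta$. Let $E$ have diameter at most $r\leq r_*$, let $x\in E$, and let $n\geq0$ be maximal with $La^nr\leq\eta$. Choose $g\in V_n$ with $x\in\Sh(g)$. By (a), $g^{-1}E$ lies in the interior of one of our disks $U$. By (a) again, $d(x,y)\leq a^{-n}/2$ for all $y\in gU$. Hence $\diam gU\leq a^{-n}\leq\Lambda r$.
\end{proof}

\begin{definition}\label{def:type}
Let $g\in V_n$, $\tilde g\in V_{\tilde n}$ and $\gamma=\tilde gg^{-1}$. We write $g\approx_R\tilde g$ if left multiplication by $\gamma$ maps $N_R(g)$ onto $N_R(\tilde g)$ and preserves the states and the order.
\end{definition}

This is an equivalence relation with finitely many classes, and it gets finer as $R$ grows. Whenever we write $g\approx_R\tilde g$, the letter $\gamma$ stands for $\tilde gg^{-1}$. Note that $\gamma\Sh(g')=\Sh(\gamma g')$ for $g'\in N_R(g)$, so that $\gamma\St_{R'}(g)=\St_{R'}(\tilde g)$ for $R'\leq R$.

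\begin{lemma}\label{lem:types}
The relations $\approx_R$ have the following properties.
\begin{itemize}
\item[(a)] If $g\approx_{R+R'}\tilde g$ and $g'\in N_{R'}(g)$, then $g'\approx_R\gamma g'$.
\item[(b)] Let $R,m\geq\kappa$, $g\in V_n$, $\tilde g\in V_{\tilde n}$ and $g\approx_R\tilde g$. If $g'\in V_{n+m}$ is a descendant of $g$, then $\gamma g'\in V_{\tilde n+m}$ is a descendant of $\tilde g$, and $g'\approx_R\gamma g'$.
\item[(c)] For every $K$ there is $R$ such that $g\not\approx_Rg'$ whenever $g'\in N_K(g)\setminus\{g\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) holds because $N_R(g')\subset N_{R+R'}(g)$ and $N_R(\gamma g')\subset N_{R+R'}(\tilde g)$.

(b) By Lemma~\ref{lem:geom}(c), every element of $N_R(g')$ is a descendant $pw$ of some $p\in N_R(g)$. Since $q(\gamma p)=q(p)$, the element $\gamma pw$ is a descendant of $\gamma p$ with the same state as $pw$. Two descendants $pw$ and $p'w'$ are compared by first comparing $p$ with $p'$ and then $w$ with $w'$, so $\gamma$ preserves their order. The same argument applies to $\gamma^{-1}$.

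(c) Let $\delta$ be a constant for which the word metric satisfies the four point condition. To each $h\neq1$ with $|h|\leq K$ we attach an integer $J=J(h)\geq1$. If $h$ has finite order, $J$ is this order. Otherwise $|h^j|$ grows linearly in $j$~\cite[Chapter III.$\Gamma$.3]{BridsonHaefliger99}. Therefore some power $J$ of $2$ satisfies $|h^{2J}|>|h^J|+2\delta$. Let $R=2K\max_hJ(h)$.

Suppose that $g\in V_n$, $g'=gh\in N_K(g)\setminus\{g\}$ and $g\approx_Rg'$. Then $\gamma gh^j=gh^{j+1}$. By induction, $g,gh,\ldots,gh^{2J}$ belong to $N_R(g)\subset V_n$. As $\gamma$ preserves the order, they form a strictly monotone sequence. Hence $h$ has infinite order. The four point condition for $1,g,gh^J,gh^{2J}$ now reads $n+|h^{2J}|\leq n+|h^J|+2\delta$, a contradiction.
\end{proof}

We fix some constants using Lemma~\ref{lem:geom}(b). Let $A_0$ satisfy $\diam\Sh(g)\leq A_0a^{-n}$ for all $n$ and $g\in V_n$. Let $R_1$ be such that $\St_{R_1}(g)$ contains the closed $\Lambda A_0a^{-n}$-neighborhood of $\Sh(g)$, and let $A_1\geq A_0$ satisfy $\diam\St_{R_1}(g)\leq A_1a^{-n}$. Put $A_2=\Lambda(A_1+1)$. Identify $Z$ with the round sphere by a homeomorphism, and let $r_0>0$ be the least $d$-distance between antipodal points. We choose $n_0$ so that
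\begin{equation}\label{eq:n0}
(A_1+A_2+1)\,a^{-n_0}<\min\{r_*,r_0\}.
\end{equation}
From now on, all levels $n$ are at least $n_0$.

\subsection{Local families}
The group $G$ acts on itself by left multiplication, on the subsets of $Z$, on the sets of such subsets, and so on.

\begin{definition}\label{def:local}
A \emph{family} is a sequence $\F=(\F_n)_{n\geq n_0}$, where $\F_n$ is a finite set of non-empty compact subsets of $Z$ of diameter at most $Aa^{-n}$, with $A$ independent of $n$. A member of $\F$ is always considered together with its level $n$. For $g\in V_n$, let $\F(g)$ be the set of members of $\F_n$ that meet $\Sh(g)$.

The family $\F$ is \emph{local} if there is $R$ such that $g\approx_R\tilde g$ implies $\gamma\F(g)=\F(\tilde g)$. A function $\chi$ from a local family to a $G$-set is \emph{local} if there is $R$ such that $g\approx_R\tilde g$ implies $\chi(\gamma F)=\gamma\chi(F)$ for all $F\in\F(g)$.

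The \emph{anchor} $o(F)$ of $F\in\F_n$ is the least $g\in V_n$ whose shadow meets $F$.
\end{definition}

The point of the next lemma is that a single $R$ serves for all deeper levels.

\begin{lemma}\label{lem:transport}
Let $\F$ be a local family, $\chi$ a local function on $\F$ and $R'\geq0$. There is $R$ with the following property. Let $g\in V_n$, $\tilde g\in V_{\tilde n}$, $g\approx_R\tilde g$, and let $m=0$ or $m\geq\kappa$. Then $\gamma$ maps the members of $\F_{n+m}$ that meet $\St_{R'}(g)$ bijectively onto the members of $\F_{\tilde n+m}$ that meet $\St_{R'}(\tilde g)$, and $\chi(\gamma F)=\gamma\chi(F)$ for each of them.
\end{lemma}

\begin{proof}
Let $R''\geq\kappa$ be as in Definition~\ref{def:local} for both $\F$ and $\chi$, and put $R=R'+R''$. If $F\in\F_{n+m}$ meets $\St_{R'}(g)$, then $F\in\F(g')$ for a descendant $g'\in V_{n+m}$ of an element of $N_{R'}(g)$. By Lemma~\ref{lem:types}(a) and (b), we have $\gamma g'\in V_{\tilde n+m}$ and $g'\approx_{R''}\gamma g'$. Hence $\gamma F\in\F(\gamma g')$ and $\chi(\gamma F)=\gamma\chi(F)$. Exchanging $g$ and $\tilde g$ gives the bijectivity.
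\end{proof}

\begin{lemma}\label{lem:local}
Let $\F$ be a local family.
\begin{itemize}
\item[(a)] The anchor is a local function. For every local function $\chi$, the pair $\big(o(F)^{-1}F,\,o(F)^{-1}\chi(F)\big)$ takes finitely many values.
\item[(b)] There is $c\in(0,1]$ such that, for all $n$, disjoint members of $\F_n$ are at distance at least $ca^{-n}$.
\item[(c)] If $\Psi$ is a local function on $\F$ whose values are non-empty subsets of a $G$-set, there is a local function $\chi$ with $\chi(F)\in\Psi(F)$ for all $F$.
\item[(d)] Let $\chi$ be a local function and $A>0$. Suppose that, for $F\in\F_n$, $\chi(F)$ is a finite set of non-empty compact subsets of the $Aa^{-n}$-neighborhood of $F$. Then the sets $\bigcup_{F\in\F_n}\chi(F)$ form a local family.
\item[(e)] Suppose that $\F_n$ is the set of edges of a connected graph in $Z$ whose faces have diameter at most $Aa^{-n}$, with $A$ independent of $n$. Then the faces form a local family.
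\end{itemize}
\end{lemma}

\begin{proof}
In each item, $R'$ denotes a sufficiently large constant provided by Lemma~\ref{lem:geom}(b).

(a) If $F\in\F(g)$, all the elements of the level of $g$ whose shadows meet $F$ belong to $N_{R'}(g)$. If $g\approx_R\tilde g$ with $R$ large, $\gamma$ maps them onto the corresponding elements for $\gamma F$ and preserves their order. Thus $o(\gamma F)=\gamma o(F)$. The second claim holds because the finite set $\{(g^{-1}F,g^{-1}\chi(F))\,;\,F\in\F(g)\}$ depends only on the $\approx_R$-class of $g$.

(b) Let $F,F'\in\F_n$ be disjoint, and let $x\in F$, $y\in F'$ realize their distance, which we may assume to be at most $a^{-n}$. Choose $g\in V_n$ with $x\in\Sh(g)$. Both sets meet $\St_{R'}(g)$. By Lemma~\ref{lem:transport}, $(g^{-1}F,g^{-1}F')$ belongs to a fixed finite set of pairs of disjoint compact sets. Hence $d(g^{-1}x,g^{-1}y)$ is bounded below by a positive constant, and Lemma~\ref{lem:geom}(a) applies.

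(c) Let $R$ be as in Definition~\ref{def:local} for $\F$, $o$ and $\Psi$. Call $F$ and $\tilde F$ equivalent if $o(F)\approx_Ro(\tilde F)$ and $o(F)^{-1}F=o(\tilde F)^{-1}\tilde F$. In each class, pick a member $F_0$ and an element $\chi(F_0)\in\Psi(F_0)$. For $F$ in this class, put
$$\chi(F)=o(F)\,o(F_0)^{-1}\chi(F_0)\in\Psi(F).$$
Let $g\approx_{R+R'}\tilde g$ and $F\in\F(g)$. Then $o(F)\in N_{R'}(g)$, so $o(F)\approx_R\gamma o(F)=o(\gamma F)$. Thus $F$ and $\gamma F$ are equivalent, and $\chi(\gamma F)=\gamma\chi(F)$.

(d) If $E\in\chi(F)$ meets $\Sh(g)$, then $F$ meets $\St_{R'}(g)$. For $g\approx_R\tilde g$ with $R$ as in Lemma~\ref{lem:transport}, the set $\gamma E$ belongs to $\chi(\gamma F)$ and meets $\Sh(\tilde g)$. The converse follows by symmetry.

(e) Let $U$ be an open face whose closure meets $\Sh(g)$. Then $\overline U\subset\St_{R'}(g)$. For $g\approx_R\tilde g$ with $R$ as in Lemma~\ref{lem:transport}, $\gamma$ maps the part of the first graph in $\St_{R'}(g)$ onto the part of the second graph in $\St_{R'}(\tilde g)$. So $\gamma U$ is a connected open set that misses the second graph and has its boundary in it. It is therefore an open face. The converse again follows by symmetry.
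\end{proof}

We refer to (c) as a \emph{local choice}. Since $G$ does not preserve $d$, conditions of size in a local choice have to be phrased through the anchor. Let the point $v$ be a member of level $n$ of a local family, and let $0<\eps<1$. We say that $E\subset Z$ is \emph{$\eps$-small at $v$} if
$$d\big(o(v)^{-1}v,\,o(v)^{-1}y\big)\leq\eps/L\quad\textrm{for all }y\in E.$$
Every sufficiently small neighborhood of $v$ has this property. By Lemma~\ref{lem:geom}(a), it implies that all points of $E$ are within $\eps a^{-n}$ of $v$.

\subsection{The graphs $\Gamma_n$}
We start from a covering of $Z$ by disks in general position.

\begin{lemma}\label{lem:disks}
There are disks $D_g$ ($g\in V_n$, $n\geq n_0$) and a number $R$ such that
\begin{itemize}
\item[(i)] $\Sh(g)\subset\inte D_g$ and $D_g\subset\St_{R_1}(g)$;
\item[(ii)] $\partial D_g\cap\partial D_{g'}$ is finite for distinct $g,g'\in V_n$;
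\item[(iii)] $g\approx_R\tilde g$ implies $\gamma D_g=D_{\tilde g}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $K=2R_1+\kappa$. By~(\ref{eq:tree}), two disks $D_g,D_{g'}$ of the same level that satisfy (i) can meet only if $g'\in N_K(g)$. Let $R_2\geq R_1$ be given for this $K$ by Lemma~\ref{lem:types}(c). Number the classes of $\approx_{R_2}$ by $1,2,\ldots$, and call the number of its class the \emph{color} of an element. It suffices to ensure (i), (iii) and
\begin{itemize}
\item[(ii$'$)] $\partial D_g\cap\partial D_{g'}$ is finite for every $g'\in N_K(g)$ of smaller color than $g$.
\end{itemize}
We proceed by induction on the color $i$, and obtain (iii) for the colors up to $i$ with $R=R_2+iK$.

Let $g\in V_n$ have color $i$. The curves $\partial D_{g'}$ occurring in (ii$'$) have pairwise finite intersections, by the induction hypothesis. So their union is a finite graph. By Lemma~\ref{lem:geom}(d), $\Sh(g)$ lies in the interior of a disk $U\subset\St_{R_1}(g)$. Remove from $Z$ a point outside $U$ and outside the graph. By (P1), the rest has plane coordinates in which the graph is polygonal. The open disk $\inte U$ contains a polygonal disk with $\Sh(g)$ in its interior. After a small perturbation, its boundary meets the graph in a finite set. Hence some disk satisfies (i) and (ii$'$).

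We choose such a disk for one element $g$ in each $\approx_{R_2+iK}$-class of color $i$, and put $D_{\tilde g}=\gamma D_g$ for the other elements $\tilde g$ of the class. Then $D_{\tilde g}$ satisfies (i). By Lemma~\ref{lem:types}(a) and the induction hypothesis, $\gamma$ preserves the colors on $N_K(g)$, and $\gamma D_{g'}=D_{\gamma g'}$ for $g'\in N_K(g)$ of color less than $i$. So $D_{\tilde g}$ satisfies (ii$'$) as well.
\end{proof}

\begin{proposition}\label{prop:Gamma}
There are simple $2$-connected cubic graphs $\Gamma_n$ in $Z$ ($n\geq n_0$) whose cells have diameter at most $A_1a^{-n}$, and whose vertices, edges and faces form local families.
\end{proposition}

\begin{proof}
Among the disks $D_g$, $g\in V_n$, keep those that are maximal for inclusion. Their interiors cover $Z$. Let $D\neq D'$ be two of them whose interiors meet. We claim that $\partial D\cap\partial D'$ has at least two points. If $\partial D'$ missed $\inte D$, this connected set would lie in $D'$, contrary to the maximality of $D$. If $\partial D'$ missed $Z\setminus D$, this connected set would either miss $D'$ or lie in $D'$. The first case contradicts the maximality of $D'$. In the second case $Z=D\cup D'$ has diameter at most $2A_1a^{-n}$, contrary to~(\ref{eq:n0}). So $\partial D'$ has points on both sides of $\partial D$, and the claim follows.

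Let $\Gamma_n^0$ be the union of the boundaries of the maximal disks. Its vertices are the points lying on at least two of these curves. Since $Z$ is connected, the claim shows that $\Gamma_n^0$ is connected and that every curve carries at least two vertices. Thus $\Gamma_n^0$ is a graph without loops, all its valences are at least $4$, and each of its edges lies on a cycle. An open face meets the interior of some maximal disk and misses its boundary, so it lies in this disk. Hence all cells of $\Gamma_n^0$ have diameter at most $A_1a^{-n}$.

The vertices and edges of the graphs $\Gamma_n^0$ form local families (Appendix~\ref{app:local}, items (1) and (2)). Let $c_0$ be the constant of Lemma~\ref{lem:local}(b) for the vertices, and let $\eps_0=\min\{c_0,A_1\}/3$. For each vertex $v$, we make a local choice of a disk $U_v$ such that
\begin{itemize}
\item $v\in\inte U_v$, and $U_v$ is $\eps_0$-small at $v$;
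\item $U_v\cap\Gamma_n^0$ consists of an initial segment of each edge at $v$, and each of these segments meets $\partial U_v$ exactly in its last point.
\end{itemize}
Such disks exist by (P1), and they are pairwise disjoint. We put
$$\Gamma_n=\Big(\Gamma_n^0\setminus\bigcup_vU_v\Big)\cup\bigcup_v\partial U_v,$$
with the points of the sets $\Gamma_n^0\cap\partial U_v$ as vertices. In this way every vertex of $\Gamma_n^0$ is replaced by a cycle of length at least $4$. So $\Gamma_n$ is simple, cubic and connected, and each of its edges lies on a cycle. A cubic graph with a cut vertex has a bridge, hence $\Gamma_n$ is $2$-connected. Every cell of $\Gamma_n$ lies in some $U_v$ or in a cell of $\Gamma_n^0$, which gives the bound on the diameters. Locality is checked in Appendix~\ref{app:local}, items (3) and (4).
\end{proof}

\subsection{The edge substitution}
Let $c_1\in(0,1]$ be the constant of Lemma~\ref{lem:local}(b) for the family of all vertices and edges of the graphs $\Gamma_n$. We put
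$$\eps=c_1/20.$$

\begin{proposition}\label{prop:theta}
There are integers $k\geq\kappa$ and $M$, with $a^k\geq2$, and a local function $\theta$ with the following properties. It assigns to each vertex $v$ of $\Gamma_n$ a vertex $\theta(v)$ of $\Gamma_{n+k}$, and to each edge $e=vw$ of $\Gamma_n$ a simple path $\theta(e)$ in $\Gamma_{n+k}$ joining $\theta(v)$ and $\theta(w)$. Moreover,
\begin{itemize}
\item[(a)] $\theta$ is injective on the vertices of $\Gamma_n$, and for $e\neq e'$ the paths $\theta(e),\theta(e')$ meet only in the image of a common endpoint of $e$ and $e'$;
\item[(b)] $d(v,\theta(v))\leq2\eps a^{-n}$, and every point of $\theta(e)$ is within $2\eps a^{-n}$ of $e$;
\item[(c)] the number $m(e)$ of edges of $\theta(e)$ satisfies $2\leq m(e)\leq M$.
\end{itemize}
\end{proposition}

\begin{proof}
For each vertex $v$ of $\Gamma_n$, make a local choice of a set $K_v$ that is $\eps$-small at $v$ and consists of a non-degenerate initial segment of each of the three edges at $v$. The sets $K_v$ are pairwise disjoint. For an edge $e=vw$, let $K_e$ be the closure of $e\setminus(K_v\cup K_w)$. The arcs $K_e$ are pairwise disjoint, and $K_e$ meets $K_v$ exactly when $v\in e$. All these sets form a local family (Appendix~\ref{app:local}, item (5)). Let $c_2$ be its constant from Lemma~\ref{lem:local}(b). We now choose $k\geq\kappa$ with
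$$a^k\geq2\quad\textrm{and}\quad A_1a^{-k}\leq\min\{\eps,c_2/3\}.$$

For $K=K_v$ or $K=K_e$, let $W(K)$ be the subgraph of $\Gamma_{n+k}$ formed by the boundaries of the faces that meet $K$. These faces cover the connected set $K$, their boundaries are cycles by (P2), and distinct faces meet only along their boundaries. Hence $W(K)$ is connected. All its points are within $A_1a^{-n-k}$ of $K$. So $W(K)$ and $W(K')$ are disjoint if $K$ and $K'$ are, and they share the boundary of a face otherwise.

For each edge $e=vw$, make a local choice of a simple path $P_e$ in $W(K_e)$ that joins $W(K_v)$ to $W(K_w)$ and meets these two graphs only in its endpoints. The paths $P_e$ are pairwise disjoint, and $P_e$ misses $W(K_u)$ for every vertex $u\notin e$. Thus each $W(K_v)$ contains three distinct endpoints of such paths. Make a local choice of a minimal connected subgraph $Y_v$ of $W(K_v)$ containing them. It is a tree, and it has a unique vertex from which the three paths to these endpoints have only their starting point in common (one of the paths may be reduced to a point). Let $\theta(v)$ be this vertex. Let $\theta(e)$ be the path $P_e$, extended within $Y_v$ to $\theta(v)$ and within $Y_w$ to $\theta(w)$.

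Property (a) holds by construction. Property (b) holds because $K_v$ lies within $\eps a^{-n}$ of $v$ and $A_1a^{-k}\leq\eps$. The endpoints of $\theta(e)$ are at distance at least $(c_1-4\eps)a^{-n}>A_1a^{-n-k}$, so $m(e)\geq2$. The function $\theta$ is local by Appendix~\ref{app:local}, item (6). Hence $m(e)$ is bounded, by Lemma~\ref{lem:local}(a).
\end{proof}

\section{Boundary parametrization}\label{sec:param}

In this section we prove Theorem~\ref{ParamTheo}, along the lines of~\cite[Sections 4 and 5]{Loridant16}. We write $\lambda=a^k$. An orientation of an edge $e$ orders and orients the edges of the path $\theta(e)$, so that we can write $\theta(e)=e_1\cdots e_{m(e)}$.

\begin{definition}\label{def:GPlus}
The ordered graph $\mathcal{G}^+$ has the oriented edges of all the graphs $\Gamma_n$ as vertices. Its arrows are $e\xrightarrow{i}e_i$ for $1\leq i\leq m(e)$.
\end{definition}

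Fix an oriented edge $e$ of $\Gamma_n$ and consider the infinite walks
$$w:\ e=f_0\xrightarrow{i_0}f_1\xrightarrow{i_1}f_2\xrightarrow{i_2}\cdots$$
in $\mathcal{G}^+$. Here $f_j$ is an edge of $\Gamma_{n+jk}$. We attach to $w$ the number
$$\phi(w)=\sum_{j\geq0}\frac{i_j-1}{m(f_0)\cdots m(f_j)}\in[0,1].$$
This is a variant of the Dumont--Thomas numeration~\cite{DumontThomas89}. We cut intervals into equal parts, because no positive eigenvector is available in general. The walks that share their first $j$ arrows with $w$ are mapped onto a closed interval $I_j(w)$, whose length lies between $M^{-j}$ and $2^{-j}$. We say that $I_j(w)$ has \emph{generation} $j$ and \emph{carries} the edge $f_j$. The intervals of generation $j$ subdivide $[0,1]$ in the lexicographical order. Reversing the orientation of $e$ reflects this subdivision. So the intervals of generation $j$ of all the edges define a subdivision of $|\Gamma_n|$.

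\begin{lemma}\label{lem:meet}
Two intervals of generation $j$ in $|\Gamma_n|$ meet if and only if the edges they carry meet.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:theta}(a), $\theta$ transforms every subgraph $H$ of $\Gamma_{n+jk}$ into a subgraph of $\Gamma_{n+(j+1)k}$, which is isomorphic to $H$ with each edge $f$ cut into $m(f)$ parts. By induction, sending each interval of generation $j$ to the edge it carries defines an isomorphism from the subdivision of $|\Gamma_n|$ onto a subgraph of $\Gamma_{n+jk}$.
\end{proof}

By Proposition~\ref{prop:theta}(b) and since $\lambda\geq2$, all the edges $f_l$ with $l\geq j$ lie within $4\eps a^{-n}\lambda^{-j}$ of $f_j$. Moreover, $\diam f_j\leq A_1a^{-n}\lambda^{-j}$. Therefore the edges $f_j$ converge to a point $\psi(w)\in Z$, and
\begin{equation}\label{eq:drift}
\dist(\psi(w),f_j)\leq4\eps a^{-n}\lambda^{-j}\qquad(j\geq0).
\end{equation}
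The next proposition shows that $\psi$ identifies the same walks as $\phi$.

\begin{proposition}\label{prop:identif}
Let $w,w'$ be infinite walks starting from edges of $\Gamma_n$, and let $j\geq0$.
\begin{itemize}
\item[(a)] If $I_j(w)$ and $I_j(w')$ meet in $|\Gamma_n|$, then $d(\psi(w),\psi(w'))\leq(2A_1+1)a^{-n}\lambda^{-j}$.
\item[(b)] Otherwise, $d(\psi(w),\psi(w'))\geq\frac12c_1a^{-n}\lambda^{-j}$.
\end{itemize}
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:meet}. In the first case the edges $f_j,f_j'$ of the two walks meet, so their union has diameter at most $2A_1a^{-n}\lambda^{-j}$. In the second case they are disjoint, so their distance is at least $c_1a^{-n}\lambda^{-j}$. Both claims now follow from~(\ref{eq:drift}), because $8\eps\leq c_1/2\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ParamTheo}]
Orient the edges of $\Gamma_n$ arbitrarily, and regard $\phi(w)$ as a point of $|\Gamma_n|$. If $\phi(w)=\phi(w')$, then Proposition~\ref{prop:identif}(a) applies for every $j$, so $\psi(w)=\psi(w')$. Hence
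$$C_n=\psi\circ\phi^{-1}:|\Gamma_n|\to Z$$
is well defined. It does not depend on the orientations. If $\phi(w)\neq\phi(w')$, then $I_j(w)$ and $I_j(w')$ are disjoint for large $j$. By Proposition~\ref{prop:identif}(b), $C_n$ is injective.

Let $t\neq t'$ lie on the same edge. Let $j\geq0$ be maximal with $|t-t'|<M^{-j}$, and put $j=0$ if $|t-t'|=1$. Intervals of generation $j$ of this edge that contain $t$ and $t'$ are equal or adjacent, and $|t-t'|\geq M^{-j-1}$. Since $M^s=\lambda$, we get
$$d(C_n(t),C_n(t'))\leq(2A_1+1)a^{-n}\lambda^{-j}\leq(2A_1+1)\lambda\,a^{-n}|t-t'|^s.$$
This proves (2). In particular, $C_n$ is continuous, hence an embedding.

Write $v^*$ and $e^*$ for the images under $C_n$ of a vertex $v$ and an edge $e$. Deleting the first arrow of a walk does not change its image under $\psi$. Therefore
\begin{equation}\label{eq:GIFS}
v^*=\lim_{j\to\infty}\theta^j(v)=\theta(v)^*,\qquad e^*=e_1^*\cup\cdots\cup e_{m(e)}^*,
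\end{equation}
which is (1).

For (3), take distinct points $x=\psi(w)$ and $y=\psi(w')$, where $w,w'$ start from edges of the cycle. Let $j$ be minimal such that $I_j(w)$ and $I_j(w')$ are disjoint. Then $d(x,y)\geq\frac12c_1a^{-n}\lambda^{-j}$. If $j=0$, the whole curve has diameter at most $2Ac_1^{-1}d(x,y)$. If $j\geq1$, then $I_{j-1}(w)\cup I_{j-1}(w')$ is an arc of the cycle. Its image contains $x$ and $y$, and by Proposition~\ref{prop:identif}(a) it has diameter at most
$$(2A_1+1)a^{-n}\lambda^{1-j}\leq2(2A_1+1)\lambda c_1^{-1}d(x,y).$$
So the theorem holds with $B_0=2(2A_1+1)\lambda/c_1$.
\end{proof}

\section{Proof of Theorem~\ref{MainTheo}}\label{sec:proof}

Let $\Gamma_n^*=C_n(|\Gamma_n|)$ be the graph in $Z$ with vertices $v^*$ and edges $e^*$. It is simple, cubic and $2$-connected. By (P2), its faces are disks, each bounded by a cycle with at least three vertices. It remains to see that they are small and that they are subdivided in finitely many ways.

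\begin{lemma}\label{lem:small}
The cells of $\Gamma_n^*$ have diameter at most $A_2a^{-n}$, and they form a local family.
\end{lemma}

\begin{proof}
Let $F$ be a face of $\Gamma_n$. By~(\ref{eq:drift}), the simple closed curve $\bigcup_{e\subset\partial F}e^*$ lies within $4\eps a^{-n}$ of $F$, so its diameter is at most $(A_1+1)a^{-n}$. By Lemma~\ref{lem:geom}(d) and the Sch\"onflies theorem, it bounds a disk $F^*$ of diameter at most $A_2a^{-n}$. Choose homeomorphisms $e\to e^*$ that send each vertex $v$ to $v^*$, and extend them to homeomorphisms $F\to F^*$. Together they form a continuous map $Z\to Z$ that moves points by at most $(A_1+A_2+1)a^{-n}$. By~(\ref{eq:n0}), it sends no point to its antipode. It is thus homotopic to the identity, and hence onto. So every open face of $\Gamma_n^*$ meets some $F^*$. As it misses $\partial F^*$, it lies in $F^*$. This gives the bound on the diameters.

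Next, choose $R'$ such that $\St_{R'}(g)$ contains the closed $(A_1+1)a^{-n}$-neighborhood of $\Sh(g)$ for $g\in V_n$. Let $R$ be given by Lemma~\ref{lem:transport} for this $R'$, the vertices and edges of the graphs $\Gamma_n$, and the function $\theta$. Let $g\approx_R\tilde g$, and let $e$ be an edge of $\Gamma_n$ that meets $\Sh(g)$. All the edges $f_j$ of all the walks starting from $e$ lie in $\St_{R'}(g)$. Lemma~\ref{lem:transport}, applied with $m=jk$ for every $j\geq0$, shows that $\gamma$ maps these walks onto the walks starting from $\gamma e$. Since $\gamma$ is continuous on $Z$, we obtain $\gamma e^*=(\gamma e)^*$. In the same way $\gamma v^*=(\gamma v)^*$ for vertices. By Lemma~\ref{lem:local}(d), the vertices and edges of the graphs $\Gamma_n^*$ form local families. By Lemma~\ref{lem:local}(e), so do the faces.
\end{proof}

Let $X_j$ be the cell decomposition of $Z$ defined by $\Gamma^*_{n_0+jk}$. By~(\ref{eq:GIFS}), $X_{j+1}$ is a subdivision of $X_j$. As before, cells are considered together with their level.

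\begin{definition}\label{def:congruent}
A cell $\sigma$ of $X_j$ and a cell $\sigma'$ of $X_{j'}$ are \emph{congruent} if the element $\gamma=o(\sigma')o(\sigma)^{-1}$ satisfies $\gamma\sigma=\sigma'$ and, for every $i\geq0$, maps the cells $\tau\subset\sigma$ of $X_{j+i}$ bijectively onto the cells of $X_{j'+i}$ contained in $\sigma'$, with $o(\gamma\tau)=\gamma o(\tau)$. We call $\gamma$ the \emph{congruence} from $\sigma$ to $\sigma'$.
\end{definition}

\begin{lemma}\label{lem:finite}
Congruence is an equivalence relation with finitely many classes. If $\gamma$ is the congruence from $\sigma$ to $\sigma'$ and $\tau\subset\sigma$ is a cell of the same or of a deeper level, then $\gamma$ is also the congruence from $\tau$ to $\gamma\tau$.
\end{lemma}

\begin{proof}
The identity is the congruence from a cell to itself, and inverses and compositions of congruences are congruences. The last claim follows from $o(\gamma\tau)o(\tau)^{-1}=\gamma$.

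By Lemma~\ref{lem:geom}(b), there is $R'$ with $\sigma\subset\St_{R'}(o(\sigma))$ for all cells $\sigma$. Let $R$ be given by Lemma~\ref{lem:transport} for this $R'$, the family of Lemma~\ref{lem:small} and the function $o$. Applying that lemma with $m=ik$, we see that $\sigma$ and $\sigma'$ are congruent as soon as
$$o(\sigma)\approx_Ro(\sigma')\quad\textrm{and}\quad o(\sigma)^{-1}\sigma=o(\sigma')^{-1}\sigma'.$$
By Lemma~\ref{lem:local}(a), this leaves finitely many classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheo}]
Let $S$ be the quotient of the disjoint union of the complexes $X_j$ obtained by identifying congruent cells through their congruences. Let $\pi_j:X_j\to S$ be the projection. By Lemma~\ref{lem:finite}, the identification of two cells agrees with the identifications of the cells in their boundaries. The only congruence from a cell to itself is the identity, so no two points of an open cell are identified. Hence $S$ is a finite CW complex with one cell for each congruence class, and the maps $\pi_j$ are combinatorial. The restrictions of the $\pi_j$ to tiles serve as characteristic maps. Each tile has at least three vertices, and $S$ is the union of its closed $2$-cells.

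A congruence from a cell of $X_j$ to a cell of $X_{j'}$ maps the subdivision induced by $X_{j+1}$ to the one induced by $X_{j'+1}$. So these subdivisions descend to a subdivision $\R(S)$ of $S$, whose pullback by $\pi_j$ is $X_{j+1}$. We define $\varphi:\R(S)\to S$ by
$$\varphi(\pi_j(x))=\pi_{j+1}(x).$$
To see that this is well defined, suppose that $\pi_j(x)=\pi_{j'}(x')$. Then $x'=\gamma x$, where $\gamma$ is a congruence defined on the smallest cell $\sigma$ of $X_j$ containing $x$. The smallest cell $\tau$ of $X_{j+1}$ containing $x$ lies in $\sigma$. By Lemma~\ref{lem:finite}, $\gamma$ is the congruence from $\tau$ to the cell $\gamma\tau$ of $X_{j'+1}$, so $\pi_{j+1}(x)=\pi_{j'+1}(x')$. The map $\varphi$ is continuous by the definition of the quotient topology. It is combinatorial, because $\pi_j$ and $\pi_{j+1}$ map each open cell of $X_{j+1}$ homeomorphically onto an open cell of $\R(S)$ and of $S$, respectively.

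Thus $\R=(S,\R(S),\varphi)$ is a finite subdivision rule, and $X_j=\R^j(X_0)$. Property (1) follows from Theorem~\ref{ParamTheo}(3) and Lemma~\ref{lem:small}. Tiles of the same type are congruent, which gives (2). Property (3), with $\lambda=a^k$, follows from Lemma~\ref{lem:small} and Lemma~\ref{lem:local}(b).
\end{proof}

\begin{remark}
Modulo congruence of the arcs $e^*$, the ordered graph $\mathcal{G}^+$ is finite. So~(\ref{eq:GIFS}) becomes a finite graph directed system of set equations whose maps are elements of $G$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{HistCor}]
Let $H$ be the history graph. It is connected. We check three properties of the map $T\mapsto o(T)$ from $H$ to $G$, which together imply that a map between connected graphs is a quasi-isometry.

First, adjacent vertices have images at bounded distance. For two tiles of the same level, this is Lemma~\ref{lem:geom}(b). If $T'\subset T$ belong to consecutive levels, the ancestor of $o(T')$ at distance $k$ has a shadow that meets $T$, and the same lemma applies.

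Second, if $|o(T)^{-1}o(T')|\leq R$, then the distance from $T$ to $T'$ in $H$ is bounded in terms of $R$. Indeed, the levels of the two tiles differ by at most $R/k$. Using the first property and enlarging $R$, we may replace the deeper tile by a tile containing it and assume that both belong to the same $X_j$. Then $\dist(T,T')\leq A\lambda^{-j}$, with $A$ depending only on $R$. Choose $i$ with $\lambda^i>AB$. If $j\geq i$, the tiles of $X_{j-i}$ containing $T$ and $T'$ meet, by Theorem~\ref{MainTheo}(3). The case $j<i$ concerns finitely many tiles.

Third, every $g\in G$ is at bounded distance from some $o(T)$. By homogeneity, $g$ lies on a bi-infinite geodesic. By thinness of triangles, it is at bounded distance from a normal ray to one of the two endpoints, and hence from some $g'\in V_{n_0+jk}$. Take for $T$ a tile of $X_j$ that meets $\Sh(g')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MarkovCor}]
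Since there are finitely many types, there is $j\geq1$ such that every tile of $X_j$ is congruent to a tile of some $X_{j'}$ with $j'<j$. Let $T_1,\ldots,T_N$ be the tiles of $X_j$, and let $\gamma_i$ be such a congruence defined on $T_i$. Then $\gamma_iT_i$ is a union of tiles of $X_j$. Moreover, $\gamma_i^{-1}$ maps every tile of a subdivision of $\gamma_iT_i$ to a tile in $T_i$ of a strictly deeper level. By induction, $\gamma_{i_0}^{-1}\cdots\gamma_{i_{l-1}}^{-1}T_{i_l}$ is a tile of some $X_{j''}$ with $j''\geq j+l$, and Theorem~\ref{MainTheo}(3) bounds its diameter.

If $G$ is a cocompact Kleinian group, an orbit map $G\to\mathbb{H}^3$ is a quasi-isometry. It induces an equivariant quasisymmetric homeomorphism from $(Z,d)$ to the Riemann sphere~\cite[Chapter 5]{BuyaloSchroeder07}. Quasisymmetric maps preserve bounded turning, and a simple closed curve with bounded turning in the Riemann sphere is a quasicircle~\cite{Ahlfors63}.
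\end{proof}

\section{Concluding remarks}\label{sec:conc}

By Theorem~\ref{MainTheo}(3), $d(x,y)$ is comparable to $\lambda^{-j}$, where $j$ is the first level at which $x$ and $y$ lie in disjoint tiles. So the quasisymmetric type of $\partial G$, which is what Cannon's conjecture is about, is determined by one finite subdivision rule of bounded valence. Our construction does not decide whether this rule is conformal in the sense of~\cite{Cannon94}. Nor does it give a useful bound on the number of tile types, and it would be interesting to compute small rules for given manifolds.

Three extensions suggest themselves. The maps of Bowen and Series are orbit equivalent to the group, and we do not know whether the partition of Corollary~\ref{MarkovCor} can be chosen with this property. For hyperbolic $3$-manifolds with cusps, one should expect vertices of unbounded valence at the parabolic points, where our uniform estimates break down. Finally, Lemmas~\ref{lem:types} and~\ref{lem:transport} and Lemma~\ref{lem:local}(a)--(d) make no use of the topology of $Z$. They could serve for boundaries that are spheres of higher dimension, but Propositions~\ref{prop:Gamma} and~\ref{prop:theta} would then need substitutes for cells of every dimension.

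\appendix
\section{Details for the proofs of Propositions~\ref{prop:Gamma} and~\ref{prop:theta}}\label{app:local}

We verify the claims of locality made in these two proofs. The setting is the same each time. We are given $g\in V_n$ and $\tilde g\in V_{\tilde n}$ with $g\approx_R\tilde g$, and a member of a local family that meets $\Sh(g)$. The construction in question only involves sets within a bounded multiple of $a^{-n}$ of this member. By Lemma~\ref{lem:geom}(b), they lie in $\St_{R'}(g)$ for a fixed $R'$, and the same holds near $\tilde g$. We take $R$ so large that Lemma~\ref{lem:transport} applies to the finitely many local families and functions obtained before. Each inclusion found for $\gamma$ also holds for $\gamma^{-1}$, and is therefore an equality.

\begin{itemize}
\item[(1)] \emph{The maximal disks.} If $D_{g'}$ meets $\Sh(g)$, then $g'\in N_{R_1+\kappa}(g)$. By Lemmas~\ref{lem:types}(a) and~\ref{lem:disks}(iii), $\gamma D_{g'}=D_{\gamma g'}$. So the disks form a local family. Every disk of the same level containing $D_{g'}$ also meets $\Sh(g)$. Hence $\gamma$ preserves maximality, and the maximal disks form a local family.

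\item[(2)] \emph{The graph $\Gamma_n^0$.} For a maximal disk $D$, the element $\gamma$ maps the maximal disks that meet $D$ onto those that meet $\gamma D$. It therefore maps the vertices and edges on $\partial D$ onto those on $\partial(\gamma D)$. Now apply Lemma~\ref{lem:local}(d).

\item[(3)] \emph{The disks $U_v$.} Since $o(\gamma v)=\gamma o(v)$, a set $E$ is $\eps_0$-small at $v$ if and only if $\gamma E$ is $\eps_0$-small at $\gamma v$. Such a set lies in $\St_{R'}(g)$, where $\gamma$ maps the edges of $\Gamma_n^0$ to those of $\Gamma_{\tilde n}^0$. So the set of disks allowed for $U_v$ is a local function of $v$, and Lemma~\ref{lem:local}(c) applies.

\item[(4)] \emph{The graph $\Gamma_n$.} The vertices and edges of $\Gamma_n$ on $\partial U_v$ are determined by $U_v$ and the edges of $\Gamma_n^0$ at $v$. Every other edge has the form $e\setminus(\inte U_v\cup\inte U_w)$ for an edge $e=vw$ of $\Gamma_n^0$. By (2) and (3), these are local functions of $v$ and of $e$. Lemma~\ref{lem:local}(d) and (e) give the locality of the vertices, edges and faces of $\Gamma_n$.

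\item[(5)] \emph{The sets $K_v$ and $K_e$.} As in (3), the set of choices allowed for $K_v$ is a local function of $v$, so a local choice is possible. Then $K_e$, which is determined by $e$, $K_v$ and $K_w$, is a local function of $e$. Apply Lemma~\ref{lem:local}(d).

\item[(6)] \emph{The function $\theta$.} We regard a subgraph as the set of its vertices and edges. Since $k\geq\kappa$, Lemma~\ref{lem:transport} applies with $m=k$. It shows that $\gamma$ maps the faces of $\Gamma_{n+k}$ that meet $K$, with their vertices and edges, onto the faces of $\Gamma_{\tilde n+k}$ that meet $\gamma K$. So $\gamma W(K)=W(\gamma K)$. The set of paths allowed for $P_e$ depends only on the subgraphs $W(K_e)$, $W(K_v)$ and $W(K_w)$, and Lemma~\ref{lem:local}(c) makes $P_e$ a local function of $e$. The set of trees allowed for $Y_v$ depends only on $W(K_v)$ and the three paths $P_e$ with $v\in e$, and the same lemma makes $Y_v$ a local function of $v$. Finally, $\theta(v)$ and $\theta(e)$ are determined by these trees and paths.
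\end{itemize}

\end{document}
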